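\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diag}{diag}
\def\G{\Gamma}
\def\g{\gamma}
\def\e{\epsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\D{\mathbb D}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\bt{\mathbf t}
\def\bw{\mathbf w}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Weyl's law and complex deformations]{On Weyl's law for cusp forms and complex deformations}
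\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Maa\ss{} cusp forms obey Weyl's law on only countably many non-compact hyperbolic surfaces of finite area. No hypothesis on multiplicities is needed. The proof combines complex perturbation theory, ergodic optimization and number theory.
\end{abstract}
\maketitle

\section{Introduction}

Let $\G\subseteq\mathrm{PSL}_2(\R)$ be a discrete cofinite group with at least one cusp. Let $\mu(\G)$ be the area of $\G\backslash\H$, and let $N_\G(R)$ be the number of linearly independent Maa\ss{} cusp forms with Laplace eigenvalue at most $R$. The group is called \emph{essentially cuspidal} if these forms satisfy Weyl's law
\[
N_\G(R)\sim\frac{\mu(\G)}{4\pi}R\qquad\text{as }R\to\infty .
\]
Selberg \cite{Selberg} proved that congruence groups are essentially cuspidal, and for a long time this was expected of all cofinite groups. The work of Phillips and Sarnak \cite{PS} reversed the expectation and led to the following (see \cite{Sarnak86,Sarnak03}):

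\begin{conjecture}\label{conj}
An essentially cuspidal group is arithmetic.
\end{conjecture}

Up to conjugacy there are countably many arithmetic groups, while the cofinite groups fill Teichm\"uller spaces of arbitrarily large dimension. We prove that the essentially cuspidal groups are as few as the conjecture predicts:

\begin{theorem}\label{main}
For all but countably many conjugacy classes of cofinite groups $\G\subseteq\mathrm{PSL}_2(\R)$ with cusps,
\begin{equation}\label{fail}
\limsup_{R\to\infty}\frac{N_\G(R)}{R}<\frac{\mu(\G)}{4\pi}.
\end{equation}
\end{theorem}

Thus Weyl's law survives no non-trivial continuous deformation of any group. Elliptic elements are allowed. The congruence groups show that the exceptional set is infinite. We do not prove that its members are arithmetic, so Conjecture \ref{conj} itself remains open.

\begin{remark}
We recall the earlier results. Colin de Verdi\`ere \cite{CdV} showed that embedded eigenvalues disappear under generic perturbations of variable curvature. Phillips and Sarnak \cite{PS} found that a cusp form is destroyed by a deformation in Teichm\"uller space if a certain Rankin--Selberg $L$-value is non-zero. After work of Deshouillers, Iwaniec, Phillips and Sarnak \cite{DIPS}, Luo \cite{Luo} proved this non-vanishing for a positive proportion of forms. He deduced that Weyl's law fails for generic deformations of $\G_0(p)$, assuming that the cuspidal multiplicities are bounded. The results of Wolpert \cite{Wolpert} on degenerating surfaces, and of Phillips and Sarnak \cite{PSchar} on characters, also assume something about multiplicities. Hillairet and Judge \cite{HJ} proved unconditionally that a generic hyperbolic triangle with one cusp has no non-constant Neumann eigenfunction. Their exceptional set may however contain every triangle which comes from a discrete group.
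\end{remark}

\begin{remark}
Our starting point was a paper of Risager \cite{Risager}. He shows that a question about cusp forms, Selberg's eigenvalue conjecture, can be read off from the poles in $\Re(s)>1/2$ of the Eisenstein series of a perturbed system. We treat Weyl's law in the same spirit, but our perturbation is not selfadjoint. The idea of transporting a lower bound for poles from one member of a holomorphic family to almost all others is due to Christiansen \cite{Christiansen}; see also \cite{BCHP}.
\end{remark}

The proof goes as follows. Consider a real analytic family of groups $\G_\tau$, and let $\tau$ become complex. The lengths $\ell(\g)$ of the closed geodesics become complex numbers, and the Dirichlet series of the scattering matrix $\Phi(s,\tau)$ converge in a sector. Near the edge of the sector they are governed by the geodesics for which $\arg\ell(\g)$ is largest. We call the family \emph{locked} at $\tau$ if finitely many closed geodesics attain the supremum, and any departure from them has a definite cost. The precise definition is in Section \ref{defect}.

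\begin{theorem}\label{poles}
If the family is locked on a disc, then for some $\tau$ in this disc $\Phi(s,\tau)$ has at least $cT^2$ poles with $\Re(s)>1/2$ and $\abs s\le T$, for all large $T$.
\end{theorem}

This is proved in Section \ref{perturbation}. Harnack's inequality then carries the lower bound back to real $\tau$, where these poles take the place of a positive proportion of the cusp forms. The main difficulty is the following result:

\begin{theorem}\label{locking}
Assume that the length of some closed geodesic has positive derivative at $\tau=0$. Then the family is locked on discs in the upper halfplane arbitrarily close to $0$.
\end{theorem}

Statements of this kind are known for \emph{generic} data. Thurston \cite{Thurston} showed that in most directions in Teichm\"uller space the maximally stretched lamination is a closed curve. Contreras \cite{Contreras} showed that a generic Lipschitz potential is optimized by a periodic orbit. For Theorem \ref{main} we need \emph{every} family, including those which stretch an irrational lamination all the time.

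In Section \ref{optimization} we assume that a family is never locked. We then find two aperiodic sets of optimal geodesics, on each of which all lengths stay proportional as $\tau$ varies. In Section \ref{number} we compare the two and obtain an identity $U_1=U_2^{\xi}$ between power series with integral coefficients, where $\xi$ is a ratio of lengths. This forces $\xi$ to be rational, which gives a contradiction.

Theorem \ref{main} is deduced in Section \ref{proof}, and Section \ref{further} contains some complements. Throughout, $C$ and $c$ denote large and small positive constants which may change from line to line.

\section{The automorphic Laplacian and the scattering matrix}\label{basics}

General references for this section are \cite{Selberg,Iwaniec,CdV}.

\subsection{Eisenstein series}
The Eisenstein series of the $i$th cusp has zero Fourier coefficient $\delta_{ij}y^s+\Phi_{ij}(s)y^{1-s}$ at the $j$th cusp. For $\Re(s)>1$
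\begin{equation}\label{dirichlet}
\Phi_{ij}(s)=\sqrt\pi\,\frac{\G(s-1/2)}{\G(s)}F_{ij}(s),\qquad F_{ij}(s)=\sum_p e^{-sL(p)} .
\end{equation}
Here $p$ runs over the oriented geodesics from the first cusp to the second, and $L(p)$ is the signed length of $p$ between the horoballs $y>1$.

\subsection{The cut-off Laplacian}
Let $Z$ be a real analytic submanifold of the Teichm\"uller space of $\G$, passing through $\G$. The nearby points $\bt\in Z$ are represented by metrics on $\G\backslash\H$ which depend analytically on $\bt$ and are independent of $\bt$ in cuspidal zones $y>Y_0$. To obtain them, take local isometries depending analytically on $\bt$ and average them in the hyperboloid model with a partition of unity.

For $Y>Y_0$ consider the functions whose zero Fourier coefficients are deleted above height $Y$, with no boundary condition at $y=Y$. On this space the Dirichlet form $\mathcal A_\bt$ has discrete spectrum with respect to the $L^2$-form $\mathcal B_\bt$. By Neumann bracketing it has at most $(\mu(\G)/4\pi+o(1))R$ eigenvalues up to $R$. All cusp forms are eigenfunctions.

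Let $\mathrm{ev}_i$ be evaluation at $Y$ of the $i$th zero coefficient, and put
\[
\M_{ij}(\lambda,\bt)=\mathrm{ev}_i\bigl((\mathcal A_\bt-\lambda\mathcal B_\bt)^{-1}\mathrm{ev}_j\bigr).
\]
Every pole of $\M$ is the eigenvalue of an eigenfunction which is not a cusp form. The matrix $\M$ sends the Neumann data of a solution to its Dirichlet data. Applying this to the Eisenstein series we get
\begin{equation}\label{cayley}
\M\cdot\bigl(sI+(1-s)\Psi\bigr)=Y(I+\Psi),\qquad \Psi=Y^{1-2s}\Phi,\quad\lambda=s(1-s).
\end{equation}

Both forms extend holomorphically to a ball $\mathcal U$ in the complexification of $Z$. We choose $\mathcal U$, independently of $Y$, so small that their numerical ranges lie in $\abs{\arg}\le\pi/16$. Then all eigenvalues lie in $\abs{\arg\lambda}\le\pi/8$. The $j$th singular value of the resolvent at $-1$ is $O_Y(1/j)$. By Weyl's inequalities there are therefore $O_Y(R)$ eigenvalues with $\abs\lambda\le R$, uniformly in $\bt$. The matrix $\M$ is meromorphic on $\C\times\mathcal U$, and \eqref{cayley} continues $\Phi$ to complex $\bt$.

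\begin{proposition}\label{harnack}
Assume that for one $Y$ and one $\bt_1\in\mathcal U$ the matrix $\M(\cdot,\bt_1)$ has at least $cR$ poles in $\abs\lambda\le R$ for all large $R$. Then \eqref{fail} holds for all real $\bt\in\mathcal U$ outside a countable union of analytic submanifolds of $Z$ of lower dimension.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the reduced polar hypersurface of $\M$, and let $\mathcal P_\bt$ be the divisor it cuts out on $\C\times\{\bt\}$. This is at most the divisor of eigenvalues, so
\[
H_R(\bt)=\frac1R\sum_{\lambda\in\mathcal P_\bt}(1+\lambda/R)^{-2}
\]
converges locally uniformly and is holomorphic. Each term has argument at most $\pi/4$ in absolute value. Hence $\Re H_R\ge0$ on $\mathcal U$, and $\Re H_R(\bt_1)\ge c$ for large $R$. By Harnack's inequality $\Re H_R(\bt)\ge c(\bt)>0$ for all $\bt\in\mathcal U$ and large $R$. The terms with $\abs\lambda>AR$ contribute $O(1/A)$. So $\mathcal P_\bt$ has at least $c'(\bt)R$ points in $\abs\lambda\le R$ for large $R$.

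Outside a countable union of analytic subsets of positive codimension, $\mathcal P_\bt$ is reduced and consists of poles of $\M(\cdot,\bt)$. For real $\bt$ each such pole accounts for a non-cuspidal eigenfunction. The bound on the total number of eigenvalues gives \eqref{fail}.
\end{proof}

\subsection{Coding of geodesics}\label{coding}
Let $\tau\mapsto\bt(\tau)$ be a real analytic curve. Choose a torsion-free subgroup of finite index in $\G$ and an ideal triangulation of its quotient. We keep the horoballs of $\G$, and call $e^{L(p)/2}$ the lambda length of $p$.

Follow a geodesic which starts at a cusp. Each time it crosses an edge, record the lambda lengths from that cusp to the left and right ends of the edge. Divide this row vector by the square root of the lambda length of the edge. By the Ptolemy relation \cite{Penner}, a left (right) turn multiplies the vector by an upper (lower) triangular matrix of determinant one. Its three entries are positive and analytic in $\tau$, and a full revolution around a cusp gives a unipotent matrix.

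A \emph{letter} $a$ consists of a crossed edge followed by $n\ge1$ left turns and $m\ge1$ right turns. Let $M_a$ be its matrix and put $\norm a=nm$. The letters are the edges of a strongly connected graph with finitely many vertices. A \emph{word} is a path in this graph and a \emph{cycle} is a closed path. Cycles correspond to closed geodesics, and $\ell(\g)$ denotes the length. A word \emph{lies on} a cycle, or is a \emph{factor} of it, if it occurs in its periodic extension.

Apart from the edges themselves, a geodesic between two cusps consists of some right turns, a word, and some left turns. We call it an \emph{arc}, and treat its two end pieces as additional letters. The sum $F(s)$ of $e^{-sL(p)}$ over all arcs and edges is a positive linear combination of the $F_{ij}$. Each $F_{ij}$ is a constant multiple of a subsum.

On vectors $(1,x)$, the $n$ left turns act by $x\mapsto x_0+x_1x$ with $x_0\asymp n$ and $x_1\asymp1$. The right turns act in the same way on $1/x$. So for $\tau$ in a small complex disc, all $M_a$ map a fixed complex neighborhood of an interval $[0,C]$ into a fixed compact subset of itself. The same holds for column vectors $(1,y)^t$. These maps are therefore uniform contractions. In particular \eqref{dirichlet} persists for complex $\tau$ and large real $s$.

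We write $O^*(1)$ for a bounded holomorphic function of $\tau$ which is real for real $\tau$. Its imaginary part is $O(\abs{\Im\tau})$. For a word $w$ put $L(w)=2\log(M_w)_{11}$. Then
\begin{equation}\label{additive}
\begin{gathered}
L(uv)=L(u)+L(v)+O^*(1),\qquad L(a)=2\log\norm a+O^*(1),\\
\Re L(w)\ge c\abs w-C .
\end{gathered}
\end{equation}
Since $\det M_w=1$, multiplying out gives
\begin{equation}\label{cross}
L(uwv)-L(uw)-L(wv)+L(w)=2\log\bigl(1+e^{-L(w)}x_w(u)\,y_w(v)\bigr).
\end{equation}
Here $x_w(u)=x/(1+xy)$, where $(1,x)$ is proportional to the first row of $M_u$ and $(1,y)^t$ to the first column of $M_w$. The function $y_w(v)$ is defined symmetrically. Both change by $O(e^{-cn})$ if the words are altered at distance at least $n$ from the place where they meet.

For real $\tau$, the points $x$ of words with different last letters lie in intervals with disjoint interiors. A word in a fixed finite set of letters stays away from the ends of its interval. So if $ua$ is such a word, $u$ is not empty, and $a'\ne a$, then
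\begin{equation}\label{separate}
x_w(uaz)-x_w(u'a'z)=\pm e^{-L(z)+O^*(1)} .
\end{equation}
The sign is given by a fixed linear ordering of the letters. The same holds for $y_w$.

Finally, suppose an arc $p$ contains a maximal factor $w_j$ lying on a cycle $\g$, and let the number $j$ of periods in $w_j$ vary. Diagonalizing $M_\g$ and using \eqref{separate} we get
\begin{equation}\label{run}
L(p)=L_0+j\ell(\g)+2\log\bigl(1+\zeta e^{-j\ell(\g)}\bigr),\qquad
\abs{\zeta e^{-j\ell(\g)}}\asymp\abs{e^{-L(w_j)}},
\end{equation}
with $L_0$ and $\zeta$ independent of $j$. This is uniform for $\g$ in a fixed finite set of letters. The same formula holds for a cycle containing $w_j$, with an error exponentially small in the length of the rest of the cycle.

\section{Complex perturbation and poles}\label{perturbation}

\subsection{The defect}\label{defect}
We assume from now on that $\ell(\g)$ has positive derivative at $0$ for some $\g$. Let $\tau$ be small with $\theta=\Im\tau>0$, and put
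\[
\beta=\sup_\g\arg\ell(\g),\qquad d(\g)=-\Im\bigl(e^{-i\beta}\ell(\g)\bigr)\ge0 .
\]
Then $\beta\asymp\theta$. We call $d(\g)$ the \emph{defect}, and define the defect of an arc in the same way from $L(p)$. A word is \emph{$\e$-tight} if it lies on a cycle of defect at most $\e$. It is \emph{tight} if this holds for every $\e>0$. The family is \emph{locked} on a disc if there is a finite set of cycles on which all tight words lie, for every $\tau$ in the disc.

Removing full revolutions from a letter $a$ lowers the defect by at least $\theta(c\log\norm a-C)$. So there is a finite set of letters, independent of $\tau$, which suffices for computing $\beta$ and contains the letters of all cycles of defect less than $\theta$.

On this finite alphabet we use Ma\~n\'e's lemma \cite{CLT,Bousch}: on a transitive subshift of finite type, a H\"older function whose periodic averages have infimum zero is the sum of a coboundary and a function $\psi\ge0$. The H\"older norms of $\psi$ and of the transfer function are at most a constant times that of the given function. The defect is the periodic sum of a function of H\"older norm $O(\theta)$. We draw three conclusions.
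\begin{enumerate}
\item[(T1)] There are tight words of every length. For every $n$, a tight word lies on a cycle all of whose factors of length $n$ are tight.
\item[(T2)] If $w$ is $\e$-tight, then $\Im L(w)=\tan\beta\,\Re L(w)+O(\theta+\e\abs w)$.
\item[(T3)] If all factors of $\g$ of length $n$ are $\e$-tight, then $d(\g)\le C\abs\g(\e+e^{-cn})$.
\end{enumerate}
For (T1), close up a recurrent orbit on which $\psi=0$, and note that there are only finitely many words of length $n$. For (T2) and (T3), note that $\psi\le\e$ along a cycle of defect at most $\e$.

\subsection{A lattice of poles}
Suppose the family is locked on a disc. A cycle of defect zero has non-constant length, since $\beta>0$. So we can pick $\tau$ in the disc such that $\Im\ell(\g)\notin\pi\Z$ for all primitive cycles of defect zero. Theorem \ref{poles} is contained in the following result.

\begin{proposition}\label{lattice}
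For this $\tau$ and all large $T$ there are at least $cT^2$ disjoint parallelograms in $\{cT\le\Re s\le\abs s\le T\}$ such that each contains a pole of $\Phi$, and $\norm{\Phi(s)}\le e^{CT}$ on their boundaries.
\end{proposition}

\begin{proof}
The set $\mathcal O$ of primitive cycles of defect zero is finite, and non-empty by (T1) and (T3). Fix $n_1$ so large that all tight words of length $n_1$ lie on $\mathcal O$, and much larger than the periods. A position in an arc is \emph{bad} if the word of length $n_1$ starting there is not tight. A \emph{run} is a maximal factor of length at least $n_1$ lying on a member of $\mathcal O$. We claim that
\begin{equation}\label{cost}
d(p)\ge c\,\#\{\text{bad positions}\}+c\sum\log\norm a-C,
\end{equation}
where the sum is over the letters outside the finite alphabet. These letters are removed as above. Among any $C$ bad positions, two are surrounded by the same long word. The stretch between them closes up to a cycle with a non-tight factor, so the sum of $\psi$ along it is at least $c$. This proves \eqref{cost}.

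Varying the number of periods in one run gives a \emph{series} of arcs. By \eqref{run} their defects tend to $-\Im(e^{-i\beta}L_0)$. Let $d_*$ be the infimum of these limits over all series. Since $e^{-\ell(\g)}$ is not real, \eqref{run} also shows that any sufficiently long run can be shortened so that the defect drops by a fixed amount. Hence in a series whose limit is close to $d_*$, all other runs are bounded. By \eqref{cost} there are finitely many such series. So finitely many \emph{minimal} series have limit $d_*$, and all others have limit at least $d_*+2\delta$ for some $\delta>0$.

Let $n_2$ be large. Call a run \emph{long} if it has length at least $n_2$. Every arc arises from a unique \emph{skeleton}, in which no long run exceeds $n_2$ by a full period, by inserting periods into the long runs. Let $p$ be a skeleton with $r$ long runs, on cycles of lengths $\ell_1,\dots,\ell_r$. Inserting $j_1,\dots,j_r$ periods gives the weight
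\[
e^{-s\sum j_i\ell_i}\,\Pi(e^{-j_1\ell_1},\dots,e^{-j_r\ell_r})^{-2s},
\]
where $\Pi$ is affine in each variable. On the polydisc of radius $2$ we have $\abs{2\log\Pi-L(p)}\le\e r$, with $\e\to0$ as $n_2\to\infty$. This is because in the middle of a long run the row and column vectors are close to eigenvectors.

Expand $\Pi^{-2s}$ in a power series and sum over the $j_i$. The result is meromorphic, with poles on the lattices $(s+\nu)\ell_i\in2\pi i\Z$, $\nu\in\Z$. At distance at least $c$ from these lattices it is bounded by $(Ce^{\e\abs s})^r\abs{e^{-sL(p)}}$.

By \eqref{cost} we have $r\le C(d(p)+C)$ and $\abs{L(p)}\le C(n_2)(d(p)+C)$. Write $s=e^{-i\beta}(x+iy)$ with $y$ large and $\abs x\le\kappa y$. Then
\[
\abs{e^{-sL(p)}}\le\exp\bigl(-y\,d(p)+\kappa y\abs{L(p)}\bigr).
\]
If first $n_2$ is large and then $\kappa$ is small, the sum over all skeletons converges away from the lattices. It continues $F$ and the $F_{ij}$ from the region $x\ge C$, and bounds them by $e^{Cy}$. The skeletons with $r=0$ contribute a function holomorphic in the whole sector. A skeleton with $r\ge1$ either generates a minimal series or has defect at least $d_*+\delta$. Those of the second kind contribute $O(e^{-(d_*+\delta/2)y})$.

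Number the minimal series by $m$, with data $L_m,\ell_m,\zeta_m$ in \eqref{run}. Put $z_m=\zeta_me^{L_m}\ne0$, and let $\abs{z_1}$ be the largest of the $\abs{z_m}$. The numbers $a_m=e^{-i\beta}(L_m-L_1)$ are real, and $\ell_m=e^{i\beta}\abs{\ell_m}$. For $\nu\ge0$ the $m$th series has poles at $s=-\nu+iye^{-i\beta}$, $y\in2\pi\Z/\abs{\ell_m}$, with residues
\[
\binom{-2s}{\nu}z_m^\nu\,e^{-(s+\nu)L_m}/\ell_m .
\]
Consider the parallelogram $s=-\nu+t+iye^{-i\beta}$, where $\abs t\le1/3$ and $y$ runs through an interval of length about $H$. We take $\nu\le\kappa y/4$, and choose the ends of the interval away from the lattices. Integrate $F(s)e^{(s+\nu)L_1}z_1^{-\nu}\binom{-2s}{\nu}^{-1}$ around it. The binomial coefficient has modulus at least one, so the error term contributes $o(1)$ if $\kappa$ is small. The residues add up to
\[
\sum_m\frac{(z_m/z_1)^\nu}{\ell_m}\sum_ye^{-ia_my}
=\frac{e^{-i\beta}H}{2\pi}\sum_{m:\ a_m\in\abs{\ell_m}\Z}(z_m/z_1)^\nu+O(1).
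\]
The last sum includes $m=1$. For a set of $\nu$ with bounded gaps, all its terms of modulus one are close to $1$. For such large $\nu$, and a large fixed $H$, the integral is not zero. So $F$ has a pole in the parallelogram, and there are $\gg T^2$ choices.
\end{proof}

\section{Ergodic optimization}\label{optimization}

In this section and the next we prove Theorem \ref{locking}. We take $\theta$ of size $1/k$ and let $k\to\infty$. To avoid passing repeatedly to subsequences we work in an ultrapower of $\R$ (see \cite{Goldblatt}), and let $k$ be an infinite integer. The constants $C,c,A$ and all implied constants are standard, and $o(1)$ means infinitesimal.

A number is \emph{moderate} if it is at most $\exp(k^{\e})$ for every standard $\e>0$. If $N$ is moderate, then so is $\exp(\log^3N)$. A \emph{window} is a disc inside $\abs{\tau-i/k}<1/(2k)$ whose inverse radius is moderate. By the transfer principle it is enough to find a window on which the family is locked.

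\subsection{Preliminaries}
We use some notions from combinatorics on words \cite{Cassaigne,Berthe}. A \emph{language} is a set of words which is closed under taking factors, and in which every word extends to both sides. Its Rauzy graph $G_n$ has the words of length $n$ as vertices and those of length $n+1$ as edges. Let $\ex(n)$ be the number of edges minus the number of vertices.

A word is \emph{left special} if it has at least two left extensions. Right special words are defined likewise, and a word with both properties is \emph{bispecial}. The bipartite \emph{extension graph} $E(w)$ joins a left extension $a$ to a right extension $b$ when $awb$ is in the language. Counting edges gives
\begin{equation}\label{euler}
\ex(n+1)-\ex(n)=\sum_{\abs w=n}\bigl(1-\text{Euler characteristic of }E(w)\bigr).
\end{equation}
Call a word \emph{thin} if it has at most $Cn$ factors of each length $n$.

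\begin{lemma}\label{tools}
\begin{enumerate}
\item[(a)] There are at most $\exp(C\log^2N)$ thin words of length at most $N$.
\item[(b)] Given $m$ harmonic functions bounded by $C$ on a disc, and $0<\e<1/2$, there is a subdisc of relative radius $c/(m\log(1/\e))$ on which each function is either everywhere $>\e$ or everywhere $<2\e$.
\item[(c)] Let $f$ be holomorphic and bounded by $1$ on a disc of finite radius. If $\abs f\le e^{-X}$ on a window inside the concentric disc of half the radius, then $\abs f\le\exp(-Xk^{-o(1)})$ on that smaller disc.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We follow \cite{RRRS}. Cut the word greedily into phrases, each a single letter or a longest factor which also starts earlier. Consider a phrase of length between $n$ and $2n$. The factors of length $4n$ starting less than $n$ places before it are first occurrences. So there are $O(1)$ such phrases, and $O(\log N)$ phrases in all. Each is described by $O(\log N)$ bits.

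(b) On the half disc, approximate the functions within $\e/4$ by polynomials of degree $O(\log(1/\e))$. Their level curves at $3\e/2$ have total degree $n=O(m\log(1/\e))$. They therefore miss a cell of a grid of relative mesh $c/n$.

(c) This is Hadamard's three circles theorem.
\end{proof}

\begin{lemma}\label{stable}
Let $N\ge k$ be moderate. Assume that at each point of a window $B$ there are at most $Cn$ tight words of each length $n\le N+1$. Then there is a window $B'\subset B$ such that every word of length at most $N+1$ which is tight somewhere in $B'$ is $e^{-cN}$-tight everywhere in $B'$.
\end{lemma}

\begin{proof}
By (T1) and (T3), such a word lies on a simple cycle of the Rauzy graph of level $N$. This is a thin cycle of length $O(N)$ and defect at most $e^{-cN}$. Apply Lemma \ref{tools}(b), with $\e=Ce^{-cN}$, to $\arg\ell(\g')-\arg\ell(\g)$ for all pairs of thin cycles of length $O(N)$. On the resulting window, a cycle which is within $\e$ of the best one at one point is within $2\e$ of the best one at every point.
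\end{proof}

We also need the following surgery. Let $\g_1,\dots,\g_r$ be cycles, where a period of $\g_i$ contains $u_iwv_i$ and $\abs{u_i}=\abs{v_i}=n$. Cut them at $w$ and join them to one cycle $\g$, in which $u_iw$ is followed by $v_{i+1}$. By \eqref{cross}
\begin{equation}\label{surgery}
\ell(\g)-\sum_i\ell(\g_i)=2\sum_i\log\frac{1+e^{-L(w)}x_w(u_i)y_w(v_{i+1})}{1+e^{-L(w)}x_w(u_i)y_w(v_i)}+O(e^{-cn}).
\end{equation}
We may make $n$ large by taking powers of the $\g_i$. If the $\g_i$ have very small defect, then $d(\g)\ge0$ gives an inequality for the right hand side.

\subsection{A first window}
\begin{lemma}\label{first}
There are a window $B_*$ and an integer $n_*\asymp k$ such that the language of words tight somewhere in $B_*$ has the following properties.
\begin{enumerate}
\item[(a)] $\ex(n)=O(1)$ for $n\le n_*$, and the words of length $n_*+1$ are $e^{-ck}$-tight throughout $B_*$.
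\item[(b)] A component of $G_{n_*}$ which is not a single cycle contains no cycle shorter than $ck$.
\item[(c)] No bispecial word has length within $ck$ of $n_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $A$ and consider the $\e$-tight words at a point $\tau$, where $\e\le e^{-CAk}$. Let $\abs w\le Ak$, and let $(a,b)$ and $(a',b')$ be disjoint edges of $E(w)$. For long $w$ and $r=2$, the main term in \eqref{surgery} is $\pm e^{-L(w)+O^*(1)}$. The sign is determined by the relative orders of $a,a'$ and of $b,b'$. Suppose $\Im L(w)$ has distance at least $C\theta$ from $\pi\Z$. Then only one sign is compatible with $d(\g)\ge0$. So $E(w)$ is a monotone relation, and hence a forest.

By (T2) and \eqref{additive}, only $O_A(1)$ prefixes of a given word violate the condition on $\Im L$. Give each word a weight equal to its number of left extensions minus one. If $E(w)$ is a forest, the total weight of the words $wb$ is at most that of $w$. Otherwise it is at most $C$ times as large. Therefore $\ex(n)=O_A(1)$ for $n\le Ak$. Lemma \ref{stable}, with $N$ a large multiple of $Ak$, now gives a window $B_*$ satisfying (a) for any $n_*\le Ak$.

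Let $\g$ be a simple cycle of length at most $ck$ in a component of $G_n$ which is not a single cycle, where $n=Ak/4$. Some edge leaves $\g$. So at some $\tau\in B_*$ there is a cycle of arbitrarily small defect containing a maximal factor $w_j$ on $\g$ of length at least $n$. By (T2), $\Im\ell(\g)\asymp\abs\g/k$ is small and positive. Hence there is $j'$ with $\abs{w_{j'}}\asymp k$, with constants independent of $A$, for which $e^{-i\beta}\zeta e^{-j'\ell(\g)}$ has argument close to $\pi/2$. By \eqref{run} and $d(\g)\ge0$, replacing $j$ by $j'$ lowers the defect by at least $e^{-Ck}-e^{-cAk}$. For large $A$ the defect becomes negative, which is impossible. This proves (b) at level $Ak/4$, and therefore at all higher levels.

It follows that a path of length $O(k)$ in $G_{Ak/4}$ passes $O(1)$ branch points. So there are $O(1)$ bispecial words with length in $[Ak/4,Ak]$, and we can choose $n_*$ as in (c).
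\end{proof}

We now pass to a new alphabet. Discard the components of $G_{n_*}$ which are single cycles. If nothing is left, the family is locked on $B_*$. Otherwise the rest consists of $O(1)$ \emph{chains}, by which we mean paths without branching between two special vertices.

Choose numbers $h\ll h_1\ll h_2\ll g$, which are powers of $k$ with distinct standard exponents in $(0,1)$, such that every chain has length at most $h$ or at least $g$. We may move the exponents closer together finitely many times, and we use this to absorb constants. By (c), a short chain joins two left special or two right special vertices.

Mark the left special vertices whose outgoing chain is long, and the right special vertices whose incoming chain is long. A \emph{block} is a path from one marked vertex to the next. There are $O(1)$ blocks, and each has length at least $g$. Two different blocks share at most $O(h)$ initial or final edges.

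\emph{From now on words are words in the blocks, and $\abs w$ counts blocks.} A word $w$, including the empty word at a marked vertex, stands for a word $\bar w$ in the old letters, of length $\asymp k(\abs w+1)$. Put $Q(w)=2e^{-L(\bar w)}$.

Let $q(awb)$ be the second difference \eqref{cross} for the blocks $a,b$ around $\bar w$. For a single block let $q(a)$ be $L(\bar a)$ minus $L$ of its final vertex. Telescoping gives
\begin{equation}\label{moebius}
\ell(\g)=\sum_vq(v),\qquad q(awb)=Q(w)\bigl(x_ay_b+O(e^{-g})\bigr),
\end{equation}
where $v$ runs over the factors starting in one period of $\g$. The bounded holomorphic functions $x_a$ and $y_b$ depend only on the blocks. By \eqref{separate}, $x_a-x_{a'}=\pm e^{-L(z)+O^*(1)}$ for blocks $a\ne a'$ with the same final vertex. Here $z$ is an $e^{-ck}$-tight word of at most $h$ old letters. The same holds for $y_b-y_{b'}$. Moreover
\begin{equation}\label{growth}
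\begin{gathered}
\abs{Q(aw)},\ \abs{Q(wb)}\le e^{-g}\abs{Q(w)},\\
-\log\abs{Q(w)}\asymp-\Re\frac{d}{d\tau}\log Q(w)\asymp k(\abs w+1).
\end{gathered}
\end{equation}
For the derivative, apply (T2) to pieces of $\bar w$ of length $n_*$ and divide by $\theta$. All this holds on a standard disc about $0$. We let $\D$ be a much smaller standard disc, which we may shrink finitely many times.

\subsection{Forests}
The argument of Lemma \ref{first} misses the words whose phase is close to $\pi\Z$. The following lemma takes care of these.

\begin{lemma}\label{planar}
Let $E$ be a bipartite graph between two finite subsets of $\C$. Assume that
\begin{enumerate}
\item[(a)] $\Im\sum_ix_i(y_{i+1}-y_i)\le0$ for every cyclic sequence of edges $(x_i,y_i)$,
\item[(b)] $\Im\bigl((x-x')(y-y')\bigr)\ne0$ whenever $x\ne x'$ and $y\ne y'$,
\item[(c)] $\sum_ix_i(y_{i+1}-y_i)=0$ for every simple circuit $y_1,x_1,y_2,x_2,\dots$ in $E$.
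\end{enumerate}
Then $E$ is a forest.
\end{lemma}

\begin{proof}
Condition (a) is cyclical monotonicity. So there are real numbers $r_y$ such that the maximum in the convex function
\[
u(x)=\max_y\bigl(\Im(xy)-r_y\bigr),\qquad x\in\C,
\]
is attained at $y$ whenever $(x,y)$ is an edge. Suppose there is a simple circuit. By (b) and (c) it has at least three $x_i$. On the segment $[x_{i-1},x_i]$ the maximum is attained at $y_i$. By (b) it is attained only at $y_i$ on the open segment. So these segments form a simple polygon.

The flux of $\nabla u$ through the polygon is $\pm\Re\sum_iy_i(x_i-x_{i-1})$, which is zero by (c). A convex function with zero flux is affine inside the polygon. But $u$ has different gradients along different sides.
\end{proof}

Consider the $O(1)$ functions $P=\sum_ix_{a_i}(y_{b_{i+1}}-y_{b_i})$, where the $a_i$ are distinct blocks with a common final vertex and the $b_i$ are distinct blocks with a common initial vertex. Adjusting the exponents, we may assume that $\sup_\D\abs P$ is either at most $e^{-g}$ or at least $e^{-h}$. In the second case we call $P$ \emph{large}. The products $(x_a-x_{a'})(y_b-y_{b'})$ are large. A window is \emph{$N$-safe} if
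\begin{equation}\label{safe}
\abs{\Im(e^{-i\beta}Q(w)P)}\ge e^{-h_2}\abs{Q(w)}
\end{equation}
holds on it for all large $P$ and all thin $w$ with $\abs w\le N$.

\begin{lemma}\label{safelemma}
For moderate $N\ge k$, every window $B\subset B_*$ contains an $N$-safe window of relative radius at least $\exp(-C\log^2N)$.
\end{lemma}

\begin{proof}
First shrink $B$ by the factor $N^{-3}$, so that $\abs{Q(w)}$ is almost constant on it. Let $\ell_0$ be the length of a simple cycle of blocks. By (T3), $\arg\ell_0=\beta+O(e^{-g})$ on $B_*$. Let $f$ be $Q(w)P/\ell_0$, divided by the value of $\abs{Q(w)/\ell_0}$ at the center. Apply Lemma \ref{tools}(b) to all the functions $\pm\Im f$, with $\e=10e^{-h_2}$. We must exclude that $\abs{\Im f}<2\e$ on the resulting window.

In that case $f$ is within $O(\e)$ of a constant on a smaller window. Since $P$ is large, Lemma \ref{tools}(c) shows that the constant has modulus at least $\exp(-hk^{o(1)})$. On the concentric disc of radius $h_1/(k(\abs w+1))$ we have $\abs f\le e^{Ch_1}$. By Lemma \ref{tools}(c) again, $f$ is constant up to $\exp(-h_2k^{-o(1)})$ on half of this disc. But by \eqref{growth}, $\abs{Q(w)}$ drops by a factor $e^{-ch_1}$ there, while $P$ is bounded. This is a contradiction.
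\end{proof}

Let $\mathcal L(B)$ be the language of block words which are tight somewhere in $B$.

\begin{proposition}\label{forest}
For moderate $N\ge k$, every window $B\subset B_*$ contains a window $B'$ with the following properties. In $\mathcal L(B')$ all graphs $E(w)$ with $\abs w\le N$ are forests. All simple cycles in the Rauzy graph of level $N$ have defect at most $e^{-N}$ throughout $B'$.
\end{proposition}

\begin{proof}
Let $N'=N^2$ and pass to an $N'$-safe window. Fix $\tau$ in it and a thin $w$ with $\abs w\le N'$. Let $E$ be the graph of pairs $(a,b)$ for which $awb$ is $e^{-Ck(\abs w+1)}$-tight.

Consider the ring of numbers of size $e^{O(h_2)}$ modulo those smaller than $e^{-Ah_2}$ for all $A$. This is a real closed field. Since $E$ has bounded size, Lemma \ref{planar} holds over this field by Tarski's principle. We apply it to the points $x_a$ and $e^{-i\beta}y_bQ(w)/\abs{Q(w)}$. Condition (a) follows from \eqref{surgery} and $d(\g)\ge0$, and (b) follows from \eqref{safe}. For a circuit, (a) applied in both directions shows that the sum in (c) is real. By \eqref{safe} the corresponding $P$ is not large, which gives (c). So $E$ is a forest.

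Using \eqref{euler} and induction on $n$, we see that the tight words at $\tau$ have $\ex(n)=O(1)$, and are thin, up to length $N'$. In terms of the old letters the number of tight words then also grows at most linearly. Now apply Lemma \ref{stable}, the previous paragraph, and (T3).
\end{proof}

\subsection{Star languages}
\emph{We now assume that the family is locked on no window.} Then $\ex(n)\ge1$ for $\mathcal L(B)$, for all windows $B\subset B_*$ and all moderate $n$. Choose $(B_0,n_0)$ for which this number is least. Subject to that, let the number of left special plus the number of right special words of length $n_0$ be greatest. Let $G$ be a component of the Rauzy graph of $\mathcal L(B_0)$ of level $n_0$ which is not a single cycle. It has $O(n_0)$ edges, and $H_1(G,\Z)$ has bounded rank.

A \emph{star language} is a language $K$ with $G_{n_0}(K)=G$ and the following property. For each $w\in K$ with $\abs w\ge n_0$ there are extensions $a_0,b_0$ such that the edges of $E(w)$ are exactly the pairs of extensions of the form $(a_0,b)$ or $(a,b_0)$.

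Collapsing the trees $E(w)$ shows that the maps $G_n(K)\to G$ are homotopy equivalences. Each left special word of length at least $n_0$ is a prefix of one of $O(1)$ infinite words with the same left extensions. We call these the \emph{left branches}, and define right branches likewise. We say that $K$ is \emph{$N$-optimal} on a window if $G_N(K)$ is strongly connected and its simple cycles have defect at most $e^{-N}$ there.

\begin{corollary}\label{stars}
For moderate $N\ge k+n_0$, every window in $B_0$ contains a window on which some star language is $N$-optimal. The words of a star language are thin.
\end{corollary}

\begin{proof}
Take $B'$ from Proposition \ref{forest}. Every edge of its Rauzy graph of level $n_0$ lies on a cycle. By minimality this graph therefore contains all those components for $B_0$ which are not single cycles. By \eqref{euler} and minimality, the forests $E(w)$ with $n_0\le\abs w\le N$ are trees.

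So every left special word has a left special extension to the right, and similarly on the other side. By maximality this extension is unique. A tree with at most one vertex of degree at least two on each side has the required form. Keep the words over $G$ up to length $N+2$, and continue the language by arbitrary choices of $a_0,b_0$. The last assertion follows from \eqref{euler}.
\end{proof}

A word $v=awb$ with $\abs w\ge n_0$ is \emph{minimal forbidden} for $K$ if $aw,wb\in K$ and $v\notin K$. We call $w$ its \emph{middle} and put
\[
J_K(v)=Q(w)(x_a-x_{a_0})(y_b-y_{b_0}).
\]

\begin{lemma}\label{expansion}
Let $K$ be a star language. There are holomorphic functions $\sigma_K=O(k)$ on $\D$, one for each edge of $G$, with the following properties.
\begin{enumerate}
\item[(a)] For every cycle $\g$ in $G$,
\begin{equation}\label{rods}
\ell(\g)=\sigma_K(\g)+\sum_vJ_K(v)\bigl(1+O(e^{-g/2})\bigr),
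\end{equation}
where $v$ runs over the minimal forbidden factors starting in one period.
\item[(b)] To each two-sided sequence $\bw$ in $K$ belongs a bounded holomorphic frame $T(\bw)\in\mathrm{SL}_2(\C)$. In these frames the matrices along $\bw$ become $\diag(e^{\sigma_K/2},e^{-\sigma_K/2})$. The frame changes by $O(e^{-ckn})$ if $\bw$ is altered at distance at least $n>n_0$ from the origin.
\item[(c)] Let $K$ be $N$-optimal on a window, with $N\ge k^2$. There is a holomorphic $\phi_K$ with $\abs{\phi_K-1}\le1/2$ such that on $\D$
\begin{equation}\label{proportional}
\sigma_K(z)=\phi_K\cdot\sigma_K(z)|_{\tau=0}+O(e^{-\sqrt N})
\end{equation}
for all $z\in H_1(G,\Z)$ with moderate coefficients. On the window, $\arg\phi_K=\beta+O(e^{-\sqrt N})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find functions $f_1,f_2$ on $K$, with $f_1(aw),f_2(wb)=O(Q(w))$, such that
\[
H(awb):=q(awb)+f_1(awb)+f_2(awb)=f_1(aw)+f_2(wb)
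\]
whenever $awb\in K$ and $\abs w\ge n_0$. By the shape of $E(w)$ it suffices that
\[
f_1(aw)=H(awb_0),\qquad f_2(wb)=H(a_0wb)-H(a_0wb_0).
\]
By \eqref{growth} this is a fixed point equation for a contraction. For an edge $v$ of $G$, let $\sigma_K(v)$ be $f_1(v)+f_2(v)$ plus the sum of $q$ over the prefixes of $v$.

Put $f_1=f_2=0$ outside $K$. In \eqref{moebius} the terms now telescope, and we are left with $\sigma_K(\g)$ and the sum of $q(awb)-f_1(aw)-f_2(wb)$ over the factors $awb\notin K$. For a minimal forbidden word this term is $J_K(awb)+O(e^{-g}Q(w))$. The words properly containing it add $O(e^{-g}Q(w))$. This proves (a).

For (b), take as first column the vector $(1,y)^t$ determined by the future of $\bw$. Take as second column a vector annihilated by the row vector of the past. Twice the logarithm of the multiplier of the first column is the sum of $q(v)$ over the factors starting at the origin. This differs from $\sigma_K$ by the coboundary of $\sum_vf_2(v)$, which we absorb in the frames.

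For (c), let $\g,\g'$ be simple cycles of $G_N(K)$. By (a), $\ell(\g)=\sigma_K(\g)+O(e^{-N})$. On the window, $\log(\ell(\g)/\ell(\g'))$ has imaginary part $O(e^{-N})$. By Lemma \ref{tools}(c) it is constant on $\D$ up to $\exp(-Nk^{-o(1)})$. Put $\phi_K=\ell(\g)/\ell(\g)|_{\tau=0}$. The simple cycles generate $H_1(G,\Z)$. As the rank is bounded, they express $z$ with moderate coefficients.
\end{proof}

Let $K$ be $N$-optimal, and let $v=awb$ be minimal forbidden with $k\abs v=o(\sqrt N)$. Extend $aw$ to the left and $wb$ to the right inside $K$ by $C\abs v$ blocks, and close up in the Rauzy graph of that level. We obtain a \emph{test cycle} with $O(\abs v)$ blocks, for which the sum in \eqref{rods} is $J_K(v)(1+O(e^{-g/2}))$. Its defect is non-negative, so
\begin{equation}\label{sign}
\Im(J_K(v)/\phi_K)\le Ce^{-g/2}\abs{J_K(v)}
\end{equation}
on the window where $K$ is optimal.

\subsection{Changing the optimal language}
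The phase of $J_K(v)$ rotates quickly with $\tau$ when $v$ is long. So \eqref{sign} fails nearby, and another language must take over. We now study this change.

Choose a moderate $D_0$ larger than $(kn_0)^2$ and than the inverse radius of $B_0$. Put $D_{i+1}=\exp(\log^3D_i)$. There is an infinite $I$ for which $W=D_{I+1}$ is still moderate. By Lemma \ref{safelemma} we can choose windows $B_{i+1}$, $0\le i\le I$, such that $B_{i+1}$ is $D_i$-safe, has radius at least $2/D_{i+1}$, and lies in the concentric half of $B_i$.

Fix a star language $K$ which is $W^2$-optimal on a window in the concentric half of $B_{I+1}$, and a point $\tau_1$ of that window. Write $\phi=\phi_K$ and $\sigma=\sigma_K|_{\tau=0}$. For a cycle $\g$ we have $\sigma(\g)\asymp k\abs\g$. By \eqref{growth}, $\Re\phi'\asymp1$ on $\D$. The errors $e^{-W}$ from \eqref{proportional} are far below every quantity to be considered, and we omit them. Put
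\[
D(w)=-\log\abs{Q(w)}\quad\text{at }\tau_1 .
\]

\begin{proposition}\label{change}
Let $i<I$ be infinite. There are a number $D\in[D_i,CD_{i+1}]$ and a star language $K'$, which is $W^2$-optimal on some window, with the following properties. Call a word $u$ \emph{deep} if $D(u)\ge D$, and put $\Delta=\sigma_{K'}-\sigma_K$.
\begin{enumerate}
\item[(a)] If $awb\in K'$ is minimal forbidden for $K$, then $D(w)\ge D-g$, and $aw$ and $wb$ are deep.
\item[(b)] Two occurrences of a deep word in a word of $K$, or of $K'$, are at least $cD/k$ blocks apart.
\item[(c)] $\sup_\D\abs{\Delta(\g)}\ge e^{-2D}$ for every cycle $\g$ of moderate length in $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The choice of $D$ and $K'$.} Consider the bispecial words $w$ of $K$ with $\abs w\ge n_0$. They are prefixes of left branches, so an interval of length $g$ contains $O(1)$ of the values $D(w)$. We can therefore divide them into \emph{clusters} of $O(1)$ words, ordered by $D(w)$. Each cluster has diameter at most $g/100$, and the gaps between clusters are at least $2g_0$, where $g_0=cg$.

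A \emph{cross-ratio} at $w$ is a function $\chi=Q(w)(x_a-x_{a'})(y_b-y_{b'})$ with $a\ne a'$ and $b\ne b'$. Let $\tau=\tau_1+\sqrt{-1}\,t$ with $0\le t\le\rho=1/D_{i+1}$. By \eqref{growth}, $\arg(\chi/\phi)$ decreases at a rate $\asymp D(w)$. By \eqref{sign} and \eqref{safe}, $\Im(J_K(v)/\phi)<0$ at $t=0$ whenever the middle of $v$ has at most $D_I$ blocks.

Let $t_j$ be the first time at which $J_K(v)/\phi$ is real for some $v$ with middle in the $j$th cluster. If there is no such time put $t_j=\rho$. There are bispecial words with length in $[n,Cn]$ for every $n_0\le n\le W$: follow $G_n(K)$ from a left special vertex to the first right special one. Hence $t_j\le\rho/2$ for some cluster with $D(w)\le C/\rho$, and fewer than $1/\rho$ clusters precede it. So for this cluster or an earlier one,
\[
t_j\le\min(\rho,t_1,\dots,t_{j-1})-\rho^2/2 .
\]
We call this the \emph{active} cluster, and put $D=g_0+\max D(w)$, the maximum being over its words. Since $B_{i+1}$ and $B_{I+1}$ are safe, we have $D\ge D_i$ and $t_j\ge1/W$.

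There are $O(1)$ cross-ratios in the active cluster. So we can choose $\delta=W^{-3l}$, with $l\ge1$ standard, such that each of them is of one of two kinds. For a \emph{near} one, $\chi/\phi$ is real at a time within $\delta/W$ of $t_j$. For a \emph{far} one, it is real at no time within $\delta W$ of $t_j$. Apply Corollary \ref{stars} in the disc of radius $\delta/W$ about the point with $t=t_j+\delta$. This gives $K'$ and a point $\tau'$ at which $K'$ is optimal.

Put $\eta=\delta D$. At $\tau'$ we have
\[
\abs{\sin\arg(\chi/\phi)}\asymp\eta\quad\text{(near)},\qquad
\abs{\sin\arg(\chi/\phi)}\ge cW\eta\quad\text{(far)}.
\]
The near $J_K(v)$ have $\Im(J_K(v)/\phi)>0$, and their arguments agree up to $O(\eta)$. The far ones have $\Im(J_K(v)/\phi)<0$. In the earlier clusters, $\Im(J_K(v)/\phi)\le-c\delta\abs{J_K(v)}$. Unless we say otherwise, functions are now evaluated at $\tau'$.

\emph{Step 2: Proof of (a) and (c).} A simple cycle $\g$ of $G_{W^2}(K')$ is optimal, so $\arg\ell(\g)\ge\arg\phi$. In \eqref{rods}, a term from an earlier cluster would outweigh all terms from the active and later clusters. So there is no such term, and (a) follows.

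Put $\Theta=\Delta(\g)/\sigma(\g)$ for one such $\g$. Let $\chi_0$ be the least modulus of a cross-ratio in the active cluster. Comparing $\g$ with the test cycle of a near word, we see that $\Im(\Theta/\phi)$ is at least $\chi_0$ divided by a moderate number.

By \eqref{proportional} for $K$ and $K'$, the function $\Delta(z)-\Theta\sigma(z)$ is a constant multiple of $\phi_{K'}$. By (a), \eqref{rods} and \eqref{growth}, it is $O(e^{-(1+c)D})$ at a standard positive point of $\D$. It is therefore that small everywhere. This gives (c).

\emph{Step 3: Two formulas.} A \emph{$K$-cycle} is a cycle of moderate length in $G$ whose minimal forbidden factors for $K$ all have deep middle. We define $K'$-cycles likewise. By Step 2 and \eqref{rods},
\begin{align}
\Theta\sigma(\g)&\approx\sum_vJ_K(v)&&\text{for $K'$-cycles,}\label{one}\\
-\Theta\sigma(\g)&\approx\sum_vJ_{K'}(v)&&\text{for $K$-cycles.}\label{two}
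\end{align}
The sums are over the minimal forbidden factors whose middle is not deep. The errors are moderate multiples of $e^{-g_0/2}\chi_0$, and so are $o(\eta\abs\Theta)$.

By Step 2 the terms of \eqref{one} belong to the active cluster. The same is true in \eqref{two}. To see this, let $v=awb$ occur there, so that $v\in K$. By (a), the one-sided extensions of $w$ in $K'$ are extensions in $K$, so $w$ is bispecial in $K$. If $w$ were in an earlier cluster, its extension graph for $K'$ would be a subtree of that for $K$. The edge $(a,b)$ would then close a circuit, which is impossible. By \eqref{sign} for $K'$, all terms of \eqref{two} have $\Im(J_{K'}(v)/\phi)<0$.

It also follows that the words of the active cluster belong to $K'$, so (T2) applies to them. Together with \eqref{separate} this gives
\[
\arg\chi\equiv\tan\beta\,\log\abs\chi+O(\theta)\pmod\pi .
\]
Within the cluster $\log\abs\chi$ varies by $o(k)$. Since $\eta=o(\theta)$, all near cross-ratios therefore have the same modulus up to bounded factors. Call it $J$.

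In \eqref{one} the imaginary part, relative to $\phi$, is positive. So the far terms have total modulus $O(1/W)$ times that of the near terms. Hence $\Im(\Theta/\phi)=O(\eta\abs\Theta)$, and
\begin{equation}\label{count}
\abs\Theta\sigma(\g)\asymp J\cdot\#\{\text{near terms}\}\qquad\text{for $K'$-cycles.}
\end{equation}
In \eqref{two} all imaginary parts have the same sign, and their sum is $O(\eta\abs\Theta\sigma(\g))$. So the far terms have total modulus $o(\abs\Theta\sigma(\g))$, and there must be a near term. Its imaginary part is $\asymp\eta J$. We conclude that
\begin{equation}\label{long}
\sigma(\g)\ge cJ/\abs\Theta\qquad\text{for all $K$-cycles and all $K'$-cycles.}
\end{equation}

\emph{Step 4: Proof of (b).} The stretch between two occurrences of a deep word closes up to a cycle. Every new factor of this cycle contains the deep word in its middle. So we obtain a $K$-cycle or a $K'$-cycle, and by \eqref{long} it suffices to show that $J/\abs\Theta\ge cD$.

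Suppose that $J/\abs\Theta=o(D)$. Cut any $K'$-cycle $\g$ at repeated near words into $K'$-cycles which contain each near word at most once. By \eqref{count} these have $o(D/k)$ blocks. So consecutive near words in $\g$ start $o(D/k)$ blocks apart, and each has a period $o(D/k)$. But they have $\asymp D/k$ blocks. By the periodicity theorem of Fine and Wilf, $\g$ has period $o(D/k)$. This is absurd, since the Rauzy graph of $K'$ of level $CD/k$ is strongly connected and not a single cycle, and so carries much longer primitive cycles.
\end{proof}

\section{Number theory}\label{number}

We keep the assumption that the family is locked on no window. Fix a spanning tree of $G$, and let $\sigma_1,\dots,\sigma_m$ be the values of $\sigma$ on the corresponding basis of $H_1(G,\Z)$. Let $\E$ be the group of their linear combinations with moderate integer coefficients.

\subsection{Expansions with integral coefficients}
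Let $i$, $D$ and $K'$ be as in Proposition \ref{change}. Fix $n\asymp D/k$ so large that all words of length $n$ are deep, and let $\mathcal Z$ be the set of simple cycles of $G_n(K')$. It has $O(1)$ members and generates $H_1(G,\Z)$. By Proposition \ref{change}(b), $\sigma(z)\asymp D$ for $z\in\mathcal Z$.

The next lemma is modelled on the description of a sheared surface by products of unipotent matrices \cite{Thurston,Bonahon}.

\begin{lemma}\label{integral}
There are $O(1)$ holomorphic functions $\alpha$, bounded by $e^{D_0}$ and depending only on $K$, with the following property. For $z\in\mathcal Z$ and every standard $A$,
\[
\Delta(z)=2\log\Bigl(1+\sum_\nu P_\nu e^{-\phi E_\nu}\Bigr)+O(e^{-AD})\qquad\text{on }\D .
\]
The sum has a standard number of terms, the $P_\nu$ are standard polynomials in the $\alpha$ with integer coefficients, and $E_\nu\in\E$ satisfies $E_\nu\asymp D$.
\end{lemma}

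\begin{proof}
After a diagonal change of the frames of size $e^{O(kn_0)}$, we may assume that $\sigma_K$ vanishes on the spanning tree. Its sum along a path with $l$ blocks is then $\phi E$, with $E\in\E$ and $E\ge ckl-D_0$.

For each left branch and each of its left extensions, fix a sequence in $K$ which ends with that extension followed by the branch. Two of these sequences with the same branch form a \emph{special pair}. Along the branch, the transition matrix between their frames is triangular. It is conjugated by the diagonal matrices of Lemma \ref{expansion}(b), and it tends to the identity. So it is an elementary matrix, with off-diagonal entry $\alpha e^{-\phi E}$. Here $E$ belongs to the path from a fixed position, $n_0+1$ blocks into the branch. We do the same for the right branches. This defines the functions $\alpha$.

Let $\g$ be a simple cycle of $G_{n'}(K')$, where $n'$ is a large standard multiple of $n$. Then $\Delta(\g)=\ell(\g)-\sigma_K(\g)+O(e^{-AD})$. A minimal forbidden factor for $K$ begins with a block followed by a prefix of a left branch, and this beginning is deep. By Proposition \ref{change}(b) there are $O(1)$ such factors per period. So $\g$ is covered by $O(1)$ maximal factors from $K$. Two consecutive ones overlap in the middle $w$ of a minimal forbidden word. Extend them to sequences in $K$, and compare their frames at the midpoint of $w$.

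We do this recursively. Suppose two sequences share a word containing $w$, but differ just to the left of it, less than $n'$ blocks from the midpoint. The shared word is then a prefix of a left branch, and we insert the corresponding special pair between the two sequences. This leaves two comparisons, each with a shared word extending further to the left. When the left end is far enough away, we proceed in the same way on the right.

After the first step the shared word is deep. By Proposition \ref{change}(b), successive steps which use the same branch are at least $cD/k$ blocks apart. So the recursion has bounded depth. At the end we are left with sequences whose frames agree up to $O(e^{-2AD})$. Thus the transition matrix is, up to such an error, a product of $O(1)$ elementary matrices with entries $\pm\alpha e^{-\phi E}$, $E\ge cD$.

The matrix of $\g$, divided by $e^{\sigma_K(\g)/2}$, is conjugate to a product of these transition matrices and matrices $\diag(1,e^{-\phi E})$ with $E\ge-D_0$. Its determinant and its trace minus one are sums of the required form. Its leading eigenvalue is a power series in these two quantities, with integer coefficients and constant term one. Truncating it proves the formula for $\g$.

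Finally, each $\g$ is homologous to a sum of $O(1)$ members of $\mathcal Z$, and the $\g$ generate $H_1(G,\Z)$. So each $z\in\mathcal Z$ is a combination of the $\g$ with standard integer coefficients.
\end{proof}

\subsection{The choice of scale}
To compare coefficients in these expansions we must rule out that a coefficient is accidentally of size $e^{-cD}$. We achieve this by the choice of $i$.

\begin{lemma}\label{scale}
There is an infinite $i<I$ such that the following holds for $D\in[D_i,CD_{i+1}]$. Let $f$ be in the ring generated by the $\alpha$, the $\sigma_l$, the moderate integers, and the $e^{-\phi E}$ with $E\in\E$, $E=o(D)$. Then either $f=O(e^{-AD})$ on $\D$ for every standard $A$, or $\sup\abs f\ge e^{-o(D)}$ on every standard disc in $\D$.
\end{lemma}

\begin{proof}
In this proof we allow all integers of size $e^{O(k)}$, both as coefficients and in the definition of $\E$. Write $\norm f=\sup_\D\abs f$. Call $f$ \emph{null} if $\norm f\le e^{-D_j}$ for all standard $j$. Otherwise its \emph{order} is the least $j$ with $\norm f\ge e^{-D_j}$. Among functions bounded by $e^{D_j}$ on a larger disc, the three circles theorem shows that passing to a standard subdisc, or to a product, raises orders above $j$ by at most one.

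We use the following observation. Fix $P_1,\dots,P_r$ bounded by $e^{D_1}$. Let $\mathcal E$ be a set of functions bounded by $e^{D_j}$, such that the non-null determinants of size at most $r$ with entries in $\mathcal E$ have bounded order. Then the non-null sums $\sum e_\nu P_\nu$ with $e_\nu\in\mathcal E$ have bounded order. For otherwise take $r+1$ such sums with large and widely separated orders. Cramer's rule gives a null linear combination of them whose coefficients are determinants, not all null. The term of lowest order with a non-null coefficient cannot cancel.

Taking the integers for $\mathcal E$, we see that the non-null $E\in\E$ have bounded order. Now consider sums $\sum n_\nu e^{-\phi E_\nu}$ with a fixed number of terms, integer $n_\nu$, and $E_\nu=O(D_j)$. Collect the terms whose exponents have null difference, and differentiate with respect to $\phi$. Vandermonde's determinant shows that the non-null sums have bounded order.

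Next fix monomials $P_1,\dots,P_r$ in the $\alpha$ and $\sigma_l$, and consider
\[
f=\sum_{\nu=1}^rn_\nu P_\nu e^{-\phi E_\nu}.
\]
By the observation, for each standard $j$ there is a standard $j'>j$ such that the non-null $f$ with $\abs{E_\nu}\le D_j$ have order at most $j'-2$.

Put $j_0=1$ and $j_{l+1}=j_l'$. Suppose only that the $E_\nu$ are bounded by $D_j$ for some standard $j$. For some $l\le r^2$, no difference $\abs{E_\nu-E_{\nu'}}$ lies in $(D_{j_l},D_{j_{l+1}}]$. Group the terms whose exponents differ by at most $D_{j_l}$. Among the non-null groups, the one with the smallest exponents dominates. Hence $f$ is null or
\begin{equation}\label{lower}
\norm f\ge\exp\bigl(-D_{j_*}-2\max\abs{E_\nu}\bigr),\qquad j_*=j_{r^2+1}.
\end{equation}

So the following internal statement holds for every standard $i$: each such $f$, with integers bounded by $e^k$ and $\abs{E_\nu}\le D_{i+2}$, satisfies \eqref{lower} or $\norm f\le e^{-D_{i+2}}$. There are countably many lists of monomials. By countable saturation, all these statements hold for one infinite $i<I$. The lemma now follows from the three circles theorem.
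\end{proof}

\subsection{Rationality of the ratios of lengths}
Fix $i$ as in Lemma \ref{scale}. Call a quantity \emph{negligible} if it is $O(e^{-AD})$ for every standard $A$.

\begin{proposition}\label{rational}
For $z_1,z_2\in\mathcal Z$, the ratio $\xi=\sigma(z_1)/\sigma(z_2)$ differs negligibly from a standard rational number.
\end{proposition}

\begin{proof}
By Lemma \ref{scale}, the ring considered there is an integral domain modulo negligible functions. We regard $\xi$ as an element of its field of fractions. Let $\mathcal R$ be the subring generated by the $\alpha$ and the $e^{-\phi E}$ with $E=o(D)$.

Fix a large $A$ and apply Lemma \ref{integral} to $z_1$ and $z_2$. The exponents which occur generate a finitely generated group. Taking the standard part of $E/D$ maps it onto a free abelian subgroup of $\R$. Choose a section $x\mapsto E(x)$ and write $u^x=e^{-\phi E(x)}$. The two expansions become $2\log U_1$ and $2\log U_2$. Here $U_1-1$ and $U_2-1$ are finite sums of positive powers of $u$ with coefficients in $\mathcal R$.

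By \eqref{proportional} for $K$ and $K'$, the function $\sigma(z_2)\Delta(z_1)-\sigma(z_1)\Delta(z_2)$ is a constant multiple of $\phi_{K'}$. So its modulus is constant on $\D$ up to a bounded factor. Suppose its expansion had a first non-zero coefficient at an exponent $x<A/4$. By Lemma \ref{scale}, its supremum on a standard disc would be $\exp(-xD\min\Re\phi+o(D))$. This depends on the disc, a contradiction. Therefore, as formal series,
\begin{equation}\label{power}
U_1\equiv U_2^{\,\xi}=\sum_{j\ge0}\binom{\xi}{j}(U_2-1)^j\pmod{u^{A/4}} .
\end{equation}

Let $r_0u^{x_0}$ be the first non-zero term of $U_2-1$. By Proposition \ref{change}(c) it exists, and $x_0\le4$. It is determined by the function $\Delta(z_2)$. So $x_0$ does not depend on $A$, and $r_0$ depends on $A$ only up to a unit $e^{-\phi E}$ of $\mathcal R$.

Let $p$ be a standard prime and take $A>4px_0$. Comparing the coefficients of $u^{px_0}$ in \eqref{power} we find
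\[
\binom{\xi}{p}r_0^{\,p}\in\mathcal R\bigl[\xi,1/(p-1)!\bigr].
\]
With $\mathcal R'=\mathcal R[\xi,1/r_0]$, it follows that
\begin{equation}\label{fermat}
\xi^p-\xi\in p\mathcal R'\qquad\text{for every standard prime }p .
\end{equation}

Let $\mathcal N$ be the group of $E=o(D)$ in $\E$ modulo the negligible ones. By Lemma \ref{scale} and Vandermonde's determinant, the corresponding exponentials span a copy of the group ring $\Z[\mathcal N]$. The ring $\mathcal R'$ has finitely many generators over $\Z[\mathcal N]$. The ideal of relations between them, over the field of fractions of $\Z[\mathcal N]$, is defined over that of $\Z[\mathcal N_0]$ for some finitely generated subgroup $\mathcal N_0$. Let $\mathcal R_0$ be the ring generated by $\Z[\mathcal N_0]$ and these generators. Then $\mathcal R'$ is free over $\mathcal R_0$, with representatives of $\mathcal N/\mathcal N_0$ as a basis. So \eqref{fermat} holds in the finitely generated domain $\mathcal R_0$.

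If $\xi$ were not rational, we could map $\mathcal R_0$ to a number field in such a way that the image of $\xi$ is irrational. By \eqref{fermat} its minimal polynomial would split into linear factors modulo almost every prime. This contradicts Chebotarev's density theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{locking}]
By Proposition \ref{rational} there is a number $X\asymp D$ such that $\sigma(z)\in X\Z$ up to a negligible error, for all $z\in\mathcal Z$. A simple cycle $z_0$ of $G$ is a combination of the $z\in\mathcal Z$ with integer coefficients $O(D^C)$. So $\sigma(z_0)\in X\Z+o(1)$. But $1\le\sigma(z_0)\le D_0=o(X)$. This contradiction shows that the family is locked on some window, and the theorem follows by transfer.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We prove the following statement by induction on the dimension: in a real analytic submanifold $Z$ of a Teichm\"uller space, \eqref{fail} fails at only countably many points. There are countably many Teichm\"uller spaces, so this implies the theorem. In dimension zero there is nothing to prove.

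Let $\dim Z\ge1$. We cover $Z$ by countably many balls $\mathcal U$ as in Section \ref{basics}, and consider one of them. The lengths of the closed geodesics determine a point of Teichm\"uller space. So there is a real analytic curve $\tau\mapsto\bt(\tau)$ in $Z\cap\mathcal U$ along which some length has positive derivative at $0$. By Theorem \ref{locking} the family is locked on a disc whose image lies in $\mathcal U$. Choose $\tau$ in this disc as in Proposition \ref{lattice}.

Take $Y$ so large that $\Psi=Y^{1-2s}\Phi$ tends to zero on the boundaries of the parallelograms as $T\to\infty$. By \eqref{cayley}, $s\M/Y$ is close to the identity there. Suppose $\M$ were holomorphic in one of the parallelograms. By the maximum principle $s\M/Y$ would be close to the identity throughout it. Solving \eqref{cayley} for $\Psi$ would then show that $\Phi$ is holomorphic there, which is false.

So $\M(\cdot,\bt(\tau))$ has at least $cR$ poles in $\abs\lambda\le R$ for all large $R$. By Proposition \ref{harnack}, \eqref{fail} holds on $Z\cap\mathcal U$ outside countably many submanifolds of lower dimension. The induction hypothesis applies to these, and the proof is complete. \qed

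\section{Further remarks}\label{further}

\subsection{Poles of the scattering determinant}
Selberg \cite{Selberg} showed that the discrete eigenvalues up to $1/4+T^2$ and the poles of $\det\Phi$ with $0<\Im s\le T$ together number $(\mu(\G)/4\pi+o(1))T^2$. Theorem \ref{main} therefore gives the following.

\begin{corollary}
For all but countably many conjugacy classes of cofinite groups with cusps, the scattering determinant has at least $c(\G)T^2$ poles with $0<\Im s\le T$ for all large $T$. In particular it has order exactly two.
\end{corollary}

For congruence groups the number of poles is $O(T\log T)$.

\subsection{What remains open}
One cannot replace the right hand side of \eqref{fail} by zero. On every once-punctured torus, the functions which are odd under the elliptic involution are cuspidal, and they supply half of the Weyl term.

Our proof gives no description of the countable exceptional set. It does not decide whether a given group is essentially cuspidal, and it says nothing about rigid groups such as the non-arithmetic Hecke triangle groups. What is left of Conjecture \ref{conj} is a question about countably many groups.

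\end{document}
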